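\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Alg}{Alg}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}

\theoremstyle{definition}
\newtheorem*{defx*}{Definition}
\newtheorem{definition}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{question}{Question}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\title{Symmetries of Torus Lefschetz Fibrations Over $S^2$\\and Their Algebraic Realisation}
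\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the braids that preserve the monodromy of a torus Lefschetz fibration. Over the $2$-sphere we give an explicit finite generating set, and we show that every fibre-preserving diffeomorphism acts on the base as the monodromy of a family of algebraic elliptic surfaces. This solves a problem of L\"onne and answers questions of Donaldson in genus one. Over the disc, we show that the group of these braids is always finitely generated.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{torus Lefschetz fibration} over the disc or the $2$-sphere is a smooth proper map $f$ from an oriented $4$-manifold whose regular fibres are tori and whose singular fibres each contain one critical point. Near this point $f$ equals $z_1^2+z_2^2$ in complex coordinates compatible with the orientations, and the vanishing cycle is required to be essential. The critical values form the \emph{branch set} $\B=\{p_1,\ldots,p_n\}$, which we assume to be non-empty. In this paper we determine the symmetries of such a fibration that are visible on the base.

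A standard system of loops around the branch points gives a \emph{global monodromy} $x=(t_1,\ldots,t_n)$, a tuple of positive Dehn twists in $\SL(2,\Z)$. The braid group $B_n$ acts on such tuples on the right, by the elementary transformations
\[
(\ldots,t_i,t_{i+1},\ldots)\cdot\sigma_i=(\ldots,t_{i+1},\,t_{i+1}^{-1}t_it_{i+1},\ldots).
\]
We write $\Stab(x)\subset B_n$ for the \emph{Hurwitz stabiliser} of $x$. Put
\[
a=\begin{bmatrix}1&0\\1&1\end{bmatrix},\qquad
b=\begin{bmatrix}1&-1\\0&1\end{bmatrix},\qquad
x_n=\underbrace{(a,b,a,b,\ldots)}_{n\text{ components}}.
\]
Moishezon and Livn\'e \cite{Moi77} proved that a torus Lefschetz fibration over $S^2$ has $n=12d$ branch points, has $x_n$ as a global monodromy, and is determined up to isomorphism by $d$. Thus there is a single orbit. Our subject is the stabiliser.

\begin{defx*}
Let $f$ be a torus Lefschetz fibration over $S^2$. The group $\Lift(f)\subset\Mod(S^2,\B)$ consists of the mapping classes that are covered by an orientation-preserving, fibre-preserving diffeomorphism of the total space.

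A \emph{path} is an embedded arc that meets $\B$ exactly in its two ends. It is \emph{matching} if the two vanishing cycles, transported along it to a common fibre, are isotopic. It is \emph{cuspidal} if their intersection number is one.
\end{defx*}

The half twist along a matching path preserves the monodromy, and so does the cube of the half twist along a cuspidal path. Algebraic geometry provides a second source of symmetries. Let $U_d$ be the space of pairs $u=(p,q)$ of complex binary forms of degrees $4d$ and $6d$ such that $q^2-p^3$ has $12d$ distinct zeros. The equation
\[
Y^2=X^3-3pX+2q
\]
defines a torus Lefschetz fibration $f_u$ over $\mathbb{CP}^1$, branched at these zeros. A loop in $U_d$ moves the zeros, and we denote the image of $\pi_1(U_d,u)$ in $\Mod(S^2,\B)$ by $\Alg(u)$. The fibrations along a loop form a locally trivial family, so $\Alg(u)\subset\Lift(f_u)$.

\begin{question}\label{q:gen}
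Is $\Lift(f)$ generated by half twists along matching paths and cubes of half twists along cuspidal paths?
\end{question}

\begin{question}\label{q:alg}
Is $\Alg(u)$ equal to $\Lift(f_u)$? Which paths are contracted by algebraic degenerations?
\end{question}

These are the genus one cases of questions that go back to Donaldson \cite{Don00}; see also \cite{AMP05,Aur06}. The closest earlier work is that of L\"onne \cite{LonA,LonB}. He computed the algebraic monodromy and reduced its comparison with the differentiable one to a problem about $\Stab(x_n)$. For $i<j$, let
\[
\sigma_{i,j}=(\sigma_{j-1}\cdots\sigma_{i+1})\,\sigma_i\,(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}.
\]
The problem is whether $\Stab(x_n)$ is generated by the $\sigma_{i,j}$ with $j-i$ even and the $\sigma_{i,j}^3$ with $j-i$ odd. L\"onne proved this for $n\le 6$, whereas the smallest fibration over $S^2$ has $n=12$.

Birman and Wajnryb \cite{BW85} had treated the analogous problem for transpositions in $S_3$, where the orbit is finite. Here the situation is different: Jackson \cite{Jac25} showed that $\Lift(f)$ has infinite index in $\Mod(S^2,\B)$. As far as we know, even the finite generation of $\Lift(f)$ was open.

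\subsection*{Generators of the Hurwitz stabiliser}

Our first result solves L\"onne's problem for every $n$.

\begin{thmx}\label{thm:A}
For every $n\ge2$, the group $\Stab(x_n)$ is generated by the $n-1$ braids
\[
\sigma_1^3,\quad \sigma_{1,3},\quad\sigma_{2,4},\quad\ldots,\quad\sigma_{n-2,n}.
\]
\end{thmx}

Over the disc there are many other orbits. Orevkov \cite{Ore15} proved that, for factorisations of a given $3$-braid into positive half twists, their number is finite. The following is the corresponding finiteness statement for stabilisers.

\begin{thmx}\label{thm:B}
The Hurwitz stabiliser of any tuple of positive Dehn twists in $\SL(2,\Z)$ is finitely generated.
\end{thmx}

\subsection*{Algebraic monodromy and degenerations}

The next two theorems answer Questions \ref{q:gen} and \ref{q:alg}.

\begin{thmx}\label{thm:C}
For every $d\ge1$ and $u\in U_d$ we have $\Lift(f_u)=\Alg(u)$. This group is generated by the half twists along $12d-2$ matching paths and the cube of the half twist along one cuspidal path.
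\end{thmx}

A \emph{simple degeneration} of $u$ is a continuous family $(p_s,q_s)$, $0\le s\le1$, which starts at $u$ and lies in $U_d$ for $s<1$, such that $q_1^2-p_1^3$ has one double zero and no other multiple zero. For $s$ close to $1$ a short segment joins the two colliding zeros. Transporting it back to $s=0$ gives an isotopy class of paths, which we say is \emph{contracted} by the degeneration.

\begin{thmx}\label{thm:D}
Let $u\in U_d$. A path is contracted by some simple degeneration of $u$ if and only if it is matching or cuspidal.
\end{thmx}

The proofs start from the method of Zhang's stable classification of torus fibrations \cite{Zha23}, which extends that of Livn\'e and Moishezon. There one works in the free product $\PSL(2,\Z)$ and contracts suitable pairs of twists to elements of order three. One also uses a generating sub-tuple to undo any conjugation of a sub-tuple with central product (compare \cite{Aur05}). This shows that a normal form can be reached. To compute a stabiliser, we must show that the different ways of reaching it differ only by local moves.

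For this purpose we draw the contracted pairs as arcs and the conjugated sub-tuples as circles. These pictures are related to the charts of \cite{KMMW05} and to the transverse maps of \cite{MP19}. A circle is removed by tethering it to an arc. The main point is that an innermost circle that is not empty surrounds at least three arcs, which makes the set of possible tethers connected.

\section{Arc systems and Hurwitz stabilisers}

\subsection{Short twists and elementary transformations}

The projection $\SL(2,\Z)\to G=\PSL(2,\Z)$ is injective on the conjugacy class of $a$, so stabilisers may be computed in $G$. From now on a \emph{twist} is a conjugate of $a$ in $G$.

We have $aba=bab$. The elements $\delta=ab$ and $\omega=aba$ have orders $3$ and $2$, and $G=\langle\delta\rangle*\langle\omega\rangle$. Hence $G$ acts on the trivalent tree $T$, simply transitively on oriented edges. Here $\delta$ fixes a vertex $v_0$ and permutes its three edges cyclically, and $\omega$ reverses one of these edges.

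The element $a=\delta^{-1}\omega$ has infinite order and sends $v_0$ to a neighbour. Therefore every twist $t$ translates a line of $T$, its \emph{axis}, by one edge. The vertices that $t$ sends to a neighbour are those of the axis, and they form one $\langle t\rangle$-orbit. We call $t$ \emph{short} if its axis contains $v_0$.

\begin{lemma}\label{lem:short}
There are exactly three pairs of short twists whose product fixes $v_0$. One of them is $(a,b)$, and all three have product $\delta$. They are permuted cyclically by the elementary transformation, and also by conjugation with $\delta$.
\end{lemma}

\begin{proof}
The twist $gag^{-1}$ is short if and only if $g^{-1}v_0\in\langle a\rangle v_0$, that is, $g\in\langle\delta\rangle\langle a\rangle$. So the short twists are the three conjugates of $a$ under $\langle\delta\rangle$, and they include $b=\delta a\delta^{-1}$. They send $v_0$ to three different neighbours. Thus for each short $s$ there is exactly one short $s'$ with $ss'v_0=v_0$, and the pairs in question are the conjugates of $(a,b)$ under $\langle\delta\rangle$. On these pairs $\sigma_1^2$ acts as conjugation by $\delta$, and $\sigma_1^3$ acts trivially because $aba=bab$.
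\end{proof}

We fix the following picture. Let $D\subset\mathbb C$ be a round disc centred at $0$, containing real points $p_1<\cdots<p_n$, and let $*$ be its lowest point. The loop $\mu_i$ follows the segment from $*$ towards $p_i$ and encircles $p_i$, so that $\mu_1\cdots\mu_n=\partial D$. A tuple $x$ is the same as a homomorphism $\rho:\pi_1(D\setminus\B,*)\to G$.

We identify $B_n$ with $\Mod(D,\B)$ in such a way that $x\cdot\varphi$ corresponds to $\rho\circ\varphi_*$. Then $\sigma_{i,j}$ is a half twist along the lower semicircle from $p_i$ to $p_j$. We use the change of coordinates principle \cite{FM12} without further comment.

\subsection{Labelled systems and flips}\label{sub:systems}

Fix a tuple $x$ of twists, with product $w$ and homomorphism $\rho$. Let $v_0,v_1,\ldots,v_\ell=wv_0$ be the geodesic in $T$, and mark $\ell$ points on $\partial D\setminus\{*\}$. Let $P$ be the universal cover of $D\setminus\B$, with a chosen lift of $*$.

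\begin{definition}
A \emph{system} $\Sigma\subset D$ is a finite disjoint union of smooth arcs and circles which meets $\B\cup\partial D$ exactly in the ends of its arcs, these ends being the $n$ branch points and the $\ell$ marked points. An arc with both ends in $\B$ is a \emph{pair}. The components of the preimage of $\Sigma$ in $P$ are \emph{walls}, and the components of its complement are \emph{regions}.

A \emph{labelling} assigns a vertex of $T$ to each region, $\rho$-equivariantly, so that
\begin{itemize}[-,topsep=2pt,itemsep=0pt]
\item the two sides of each wall have adjacent labels;
\item the lift of $\partial D$ at the chosen base point reads $v_0,\ldots,v_\ell$.
\end{itemize}
Each wall is then labelled by an edge of $T$. We say that $\Sigma$ is \emph{compatible} with $x$ if it admits a labelling.
\end{definition}

Labelled systems are considered up to isotopies of $D$ that fix $\B\cup\partial D$. Composing a labelling with the lift of $\varphi\in B_n$ shows that
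\begin{equation}\label{eq:equiv}
\Sigma\text{ is compatible with }x\cdot\varphi\iff\varphi(\Sigma)\text{ is compatible with }x.
\end{equation}
If $\Sigma$ has no circles, then every component of $D\setminus\Sigma$ meets $\partial D$, so there is at most one labelling.

Labelled systems come from equivariant maps $F:P\to T$. If $F$ is transverse to the midpoints of the edges, then their preimage is a labelled $1$-manifold. Conversely, a labelled system arises in this way from the map that sends a thin neighbourhood of each wall to its edge and the rest of each region to its vertex.

In particular, labelled systems exist. Near each branch point take one radial segment, with labels running along the axis of the local monodromy, and near $\partial D$ take the prescribed labels. This defines $F$ over these neighbourhoods. It extends equivariantly because $T$ is contractible, and the extension can be made transverse. In the same way, a labelled system given on a smaller disc in the interior of $D$ extends to $D$.

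\begin{definition}
A \emph{band} for a labelled system $\Sigma$ is an embedded arc $\gamma$ in the interior of $D\setminus\B$ that meets $\Sigma$ exactly in its ends, transversally. It is \emph{admissible} if the walls at the two ends of a lift of $\gamma$ have the same label.

For an admissible band, the \emph{surgery} $\Sigma_\gamma$ is obtained by deleting two small intervals of $\Sigma$ at the ends of $\gamma$ and inserting two parallel copies of $\gamma$. If a lift of $\gamma$ lies in a region labelled $v$ and ends on walls labelled $\{v,v'\}$, then the strip between the two copies receives the label $v'$. The surgery is a \emph{flip} if $\gamma$ joins two different arcs, and an \emph{absorption} if $\gamma$ joins a circle to another component.
\end{definition}

A surgery is undone by the surgery along the \emph{dual band}, which crosses the strip. The inverse of a flip is a flip. Flips preserve the number of circles, and absorptions lower it by one. Surgeries along disjoint admissible bands can be performed in either order, with the same result.

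A circle is \emph{innermost} if it surrounds no other circle, and \emph{empty} if it surrounds no other component. A \emph{tether} of an innermost circle $c$ is a band inside $c$ that joins $c$ to a pair.

\begin{lemma}\label{lem:basic}
Let $\Sigma$ be a labelled system.
\begin{enumerate}[(a),topsep=2pt,itemsep=0pt]
\item The monodromy along each circle is trivial.
\item The monodromy around a pair, read in an adjacent region labelled $gv_0$, is $g\delta g^{-1}$.
\item An innermost circle that is not empty surrounds at least three pairs.
\item Let $\gamma$ be a band with exactly one end on a pair $\alpha$. Then some power of the Dehn twist along the boundary of a small neighbourhood of $\alpha$ makes $\gamma$ admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The deck transformation given by the circle preserves a wall and both of its sides. So its monodromy fixes an oriented edge of $T$.

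(b) We may assume $g=1$. The loop around the pair is a product of two meridians, each of which crosses $\Sigma$ once. Their monodromies are therefore short, and their product fixes $v_0$. Apply Lemma \ref{lem:short}.

(c) Every component inside the circle is a pair. If there are $j$ of them, then by (b) the monodromy along the circle is conjugate to $\delta^j$. By (a), $3$ divides $j$.

(d) Fix the initial point of a lift of $\gamma$, at the end that is not on $\alpha$, and let $v$ be the label of the region containing this lift. The Dehn twist replaces the terminal wall by its translate under a loop around $\alpha$. By (b), the label of this wall then runs through all three edges at $v$.
\end{proof}

We refer to the operation in (d) as \emph{rewinding}. It changes $\gamma$ only near $\alpha$.

An innermost circle can now be removed: delete it if it is empty, and otherwise absorb it along an admissible tether. We call either operation a \emph{reduction}. Repeating it shows that $x$ has a compatible system without circles.

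Let $\mathcal G(x)$ be the graph whose vertices are the isotopy classes of such systems and whose edges are the flips. By \eqref{eq:equiv}, the group $\Stab(x)$ acts on $\mathcal G(x)$. The following is our main tool.

\begin{theorem}\label{thm:connected}
For every tuple $x$ of twists, the graph $\mathcal G(x)$ is connected.
\end{theorem}

We postpone its proof to Section \ref{sec:livne}.

\begin{remark}
By Lemma \ref{lem:basic}(a), a circle encloses a sub-tuple with trivial product in $G$, and crossing the circle conjugates this sub-tuple. Absorption is thus a geometric form of the way such conjugations are undone in \cite[Subsection 2.1]{Zha23}. Positivity of the twists enters in (c): for an achiral fibration, a circle could surround just two pairs, with monodromies $\delta$ and $\delta^{-1}$.
\end{remark}

\subsection{Generators of the stabiliser}

Write $\alpha_i=[p_{2i-1},p_{2i}]$. The mapping classes of a disc with $2m$ branch points that preserve $\alpha_1\cup\cdots\cup\alpha_m$ form the ribbon braid group $R_m$. Collapsing the $\alpha_i$ gives an exact sequence
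\[
1\longrightarrow K\longrightarrow R_m\longrightarrow B_m\longrightarrow1,
\qquad K=\langle\sigma_1,\sigma_3,\ldots,\sigma_{2m-1}\rangle\cong\Z^m.
\]
The standard generators of $B_m$ lift to the braids $\theta_i=\sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\Sigma$ be a system without circles. Only finitely many tuples $y$ in the orbit of $x$ are compatible with $\Sigma$. Indeed, $y_i$ moves $v_0$ by at most the number of crossings of $\mu_i$ with $\Sigma$, and only finitely many elements of $G$ do so.

Up to the action of $B_n$, there are finitely many systems without circles, and finitely many such systems equipped with a band. By \eqref{eq:equiv}, it follows that $\Stab(x)$ has finitely many orbits of vertices and of edges in $\mathcal G(x)$.

Cutting $D$ along the arcs of a vertex $\Sigma$ that meet $\partial D$ shows that the stabiliser of $\Sigma$ in $B_n$ is a product of ribbon braid groups. It is therefore finitely generated. It permutes the finitely many tuples above, so its intersection with $\Stab(x)$ has finite index in it and is finitely generated as well.

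By Theorem \ref{thm:connected}, the group $\Stab(x)$ thus acts on a connected graph with finite quotient and finitely generated vertex stabilisers. Such a group is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $x=x_n$ and $m=\lfloor n/2\rfloor$, and let $H$ be the group generated by the listed braids. The braid $\sigma_1^3$ fixes $x$ by Lemma \ref{lem:short}. The braid $\sigma_{i,i+2}$ fixes $x$ because the $i$-th and $(i+1)$-th components of $x\cdot\sigma_{i+1}$ are equal. Hence $H\subset\Stab(x)$.

The braid relations give
\begin{align}
\sigma_{i,i+2}\,\sigma_{i+1}\,\sigma_{i,i+2}^{-1}&=\sigma_i,\label{eq:conj}\\
\sigma_{2i-1,2i+1}\,\sigma_{2i}^3\,\sigma_{2i,2i+2}&=\theta_i\,\sigma_{2i+1}.\label{eq:theta}
\end{align}
For example, the left side of \eqref{eq:theta} with $i=1$ is
$(\sigma_2\sigma_1\sigma_2^{-1})\sigma_2^3(\sigma_2^{-1}\sigma_3\sigma_2)=\sigma_2\sigma_1\sigma_3\sigma_2\sigma_3$.
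Thus $H$ contains every $\sigma_i^3$ and every $\theta_i\sigma_{2i+1}$.

\smallskip
\textbf{Step 1.} We show that $\Stab(x)$ is transitive on the vertices of $\mathcal G(x)$.

If $n$ is even, then $w=\delta^m$ and $\ell=0$, and we put $\Sigma_0=\alpha_1\cup\cdots\cup\alpha_m$. If $n$ is odd, then $w=\delta^ma$ and $\ell=1$. In that case we mark the rightmost point of $D$ and add to $\Sigma_0$ the horizontal segment $\beta$ from $p_n$ to this point. In both cases $B_n$ is transitive on the systems without circles, and the stabiliser of $\Sigma_0$ is $R_m$.

Call a tuple $y$ in the orbit of $x$ \emph{paired} if each $(y_{2i-1},y_{2i})$ is one of the three pairs in Lemma \ref{lem:short}. For odd $n$ this forces $y_n=a$. By the proof of Lemma \ref{lem:basic}(b), a tuple compatible with $\Sigma_0$ is paired.

Conversely, suppose that $y$ is paired. Then the monodromy of $D\setminus\Sigma_0$ lies in $\langle\delta\rangle$, so we may label the base region by $v_0$ and extend equivariantly. This is a labelling because every $y_i$ is short.

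The group $K$ is transitive on paired tuples by Lemma \ref{lem:short}. Now any vertex can be written as $\varphi(\Sigma_0)$ with $\varphi\in B_n$, and $x\cdot\varphi$ is paired by \eqref{eq:equiv}. After multiplying $\varphi$ on the right by an element of $K$, we have $\varphi\in\Stab(x)$.

\smallskip
\textbf{Step 2.} We show that $V=R_m\cap\Stab(x)$ lies in $H$.

Each element of $R_m$ has the form $hk$, where $h$ is a word in the $\theta_i\sigma_{2i+1}$ and $k\in K$. As $h\in H$, this element fixes $x$ if and only if $k$ does. By Lemma \ref{lem:short}, this happens exactly when $k$ is a product of powers of the $\sigma_{2i-1}^3$.

\smallskip
\textbf{Step 3.} Suppose that $s\in\Stab(x)$ and that $s(\Sigma_0)$ is the flip of $\Sigma_0$ along a band $\gamma$. We show that $s\in H$.

We use the formula
\begin{equation}\label{eq:action}
(y_1,y_2,y_3)\cdot\sigma_{1,3}^{-1}=(y_1y_3y_1^{-1},\ y_1y_3^{-1}y_2y_3y_1^{-1},\ y_1).
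\end{equation}

First suppose that $\gamma$ joins two pairs. Let $\gamma_0$ be the lower semicircle joining the midpoints of $\alpha_1$ and $\alpha_2$. Surgery along $\gamma_0$ replaces these two pairs by $[p_2,p_3]$ and the lower semicircle from $p_1$ to $p_4$. The result is $\sigma_{1,3}^{-1}(\Sigma_0)$: by \eqref{eq:action}, the braid $\sigma_{1,3}^{-1}$ sends $\mu_1\mu_2$ to a conjugate of $\mu_2\mu_3$ and sends $\mu_3\mu_4$ to $\mu_1\mu_4$.

Choose $\varphi\in R_m$ with $\varphi(\gamma_0)=\gamma$, so that $s(\Sigma_0)=\varphi\sigma_{1,3}^{-1}(\Sigma_0)$, and put $y=x\cdot\varphi$. Both $y$ and $y\cdot\sigma_{1,3}^{-1}$ are paired. By \eqref{eq:action} we get
\[
y_1y_2=y_3y_4=y_1y_4=\delta,
\]
and hence $(y_1,y_2)=(y_3,y_4)$.

The full twist on the first four strands preserves $\Sigma_0$ and $\gamma_0$, and it conjugates $y_1,\ldots,y_4$ by $\delta^2$. The half twists along $\alpha_3,\ldots,\alpha_m$ also preserve $\Sigma_0$ and $\gamma_0$. Multiplying $\varphi$ on the right by such elements, we can arrange that $y=x$. Then $\varphi\in V$ and $s\in\varphi\sigma_{1,3}^{-1}V\subset H$.

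Next suppose that $n$ is odd and that $\gamma$ joins a pair to the lower side of $\beta$. Let $\gamma_0$ be a lower semicircle from $\alpha_m$ to $\beta$. As before, surgery along $\gamma_0$ gives $\sigma_{n-2,n}^{-1}(\Sigma_0)$, and $\gamma=\varphi(\gamma_0)$ for some $\varphi\in R_m$. Both $y=x\cdot\varphi$ and $y\cdot\sigma_{n-2,n}^{-1}$ are paired. By \eqref{eq:action} the last component of the latter is $y_{n-2}$, so $(y_{n-2},y_{n-1})=(a,b)$. Half twists along $\alpha_1,\ldots,\alpha_{m-1}$ now arrange that $y=x$, and again $s\in H$.

Finally suppose that $\gamma$ ends on the upper side of $\beta$. Up to $R_m$, it is an upper semicircle from $\alpha_m$ to $\beta$. After the surgery, the arc that ends on $\partial D$ passes above the new pair, so the dual band meets it on its lower side. The two sides of this arc are distinguished at $\partial D$, and are thus preserved by braids. Hence $s^{-1}(\Sigma_0)$ is a flip of $\Sigma_0$ of the previous kind, and $s^{-1}\in H$.

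\smallskip
\textbf{Step 4.} Let $s\in\Stab(x)$ be arbitrary. By Theorem \ref{thm:connected} and Step 1, there are elements $1=s_0,s_1,\ldots,s_r$ of $\Stab(x)$ such that consecutive vertices $s_j(\Sigma_0)$ are related by a flip and $s_r(\Sigma_0)=s(\Sigma_0)$. Step 3 gives $s_{j-1}^{-1}s_j\in H$ for each $j$, and Step 2 gives $s_r^{-1}s\in H$. Therefore $s\in H$.
\end{proof}

All the generators proposed by L\"onne fix $x_n$, and they include those of Theorem \ref{thm:A}. So they too generate $\Stab(x_n)$.

\section{Algebraic families and degenerations}

\subsection{Realisation of the generators}\label{sub:real}

Let $m=6d$ and $n=2m$. The space $U_d$ is connected, so it suffices to prove Theorems \ref{thm:C} and \ref{thm:D} at one point. In an affine coordinate $z$ we take
\[
u_0=(p,q)=(1,z^m).
\]
The branch points are the $n$-th roots of unity, which we number in cyclic order.

Along the radius from $0$ to a branch point, $q$ runs through the real segment from $0$ to $\pm1$, with alternating signs. As $q$ tends to $1$ or to $-1$, the middle root of $X^3-3X+2q$ collides with one or the other of the outer roots. So the vanishing cycles alternate between two curves that meet once.

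Choose $*$ near $\infty$, join it to $0$ through the gap between $p_n$ and $p_1$, and continue along the radii. The resulting global monodromy is conjugate to $x_n$. In this picture $\sigma_{i,j}$ is a half twist along the union $\eta_{i,j}$ of the radii to $p_i$ and $p_j$.

The algebraic realisation of the generators is due to L\"onne \cite{LonA,LonB}. We give a direct proof, since we also need the accompanying degenerations.

\begin{lemma}\label{lem:real}
The group $\Alg(u_0)$ contains the images of $\sigma_1^3$ and of all the $\sigma_{i,i+2}$. Moreover, some matching path and some cuspidal path are contracted by simple degenerations of $u_0$.
\end{lemma}

\begin{proof}
In all the families below $q$ is monic of degree $m$ and $\deg p\le1$, so $\infty$ is never a branch point.

Let $e=p_i^m=p_{i+2}^m\in\{\pm1\}$. Keep $p=1$ and deform $q=z^m+es$ from $s=0$ to a value close to $1$. The solutions of $q=e$ move radially into a small disc about $0$, while those of $q=-e$ move radially outwards. Now
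\[
q=e+\prod_{j=1}^m(z-\zeta_j)
\]
with small $\zeta_j$. We may move the $\zeta_j$ freely in the small disc, keeping them distinct. During this motion the solutions of $q=-e$ stay in small disjoint discs about the roots of $z^m=-2e$.

Exchanging two of the $\zeta_j$ along the shortened $\eta_{i,i+2}$ and then returning to $u_0$ realises $\sigma_{i,i+2}^{\pm1}$. Letting these two points collide instead contracts the matching path $\eta_{i,i+2}$.

For the cube, consider
\[
(p,q)=\bigl((\cos\vartheta)^{2/3},\ z^m-\sqrt{-1}\,\sin\vartheta\bigr),\qquad0\le\vartheta<\pi/2 .
\]
The branch points are given by $z^m=\pm\cos\vartheta+\sqrt{-1}\,\sin\vartheta$. They stay on the unit circle and approach each other in consecutive pairs. Fix $\vartheta$ close to $\pi/2$, put $\varepsilon=(\cos\vartheta)^{2/3}$, and let $\zeta_1,\ldots,\zeta_m$ be the roots of $q$. We number them so that $\zeta_1$ lies near a pair $p_i,p_{i+1}$ with $i<n$.

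Now vary $p=\varepsilon(1-z/\xi)$, where $\xi$ ranges over the radial ray from $\infty$ to $\zeta_1$ and over a small disc about $\zeta_1$. Near $\zeta_j$ we have $p(z)=p(\zeta_j)+O(\varepsilon|z-\zeta_j|)$. By Rouch\'e's theorem the zeros of $q^2-p^3$ are therefore
\[
\zeta_j\pm\frac{p(\zeta_j)^{3/2}}{q'(\zeta_j)}\,(1+o(1)),\qquad 1\le j\le m,
\]
where the error tends to $0$ with $\varepsilon$, uniformly in $\xi$.

Let $\xi$ come from $\infty$, go once around $\zeta_1$, and return. Then $p(\zeta_1)$ winds once around $0$, and the other values $p(\zeta_j)$ do not wind. The two zeros near $\zeta_1$ make three half turns, and the other pairs contribute nothing. This realises $\sigma_i^{\pm3}$, and hence also $\sigma_1^3$, by \eqref{eq:conj}. Letting $\xi$ tend to $\zeta_1$ instead contracts the cuspidal path $\eta_{i,i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\varphi\in\Lift(f_{u_0})$, and choose a representative that fixes $*$. Then $\rho\circ\varphi_*$ is conjugate to $\rho$. Pushing $*$ along a loop induces an inner automorphism of $\pi_1(S^2\setminus\B,*)$ and does not change the class of $\varphi$ in $\Mod(S^2,\B)$. Since $\rho$ is surjective, we may therefore assume that $\rho\circ\varphi_*=\rho$.

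Every mapping class of $(S^2,\B)$ fixing $*$ comes from $B_n$, so $\varphi$ lies in the image of $\Stab(x_n)$. By Theorem \ref{thm:A} and Lemma \ref{lem:real}, this image lies in $\Alg(u_0)$, which in turn lies in $\Lift(f_{u_0})$. The three groups thus coincide, and Theorem \ref{thm:A} provides the stated generators.
\end{proof}

\subsection{Matching paths and cuspidal paths}

We return to the picture of Section 2.

\begin{proposition}\label{prop:paths}
Let $n\ge4$ be even. Then $\Stab(x_n)$ acts transitively on the isotopy classes of cuspidal paths in $D$, and also on those of matching paths.
\end{proposition}

\begin{proof}
Here $\ell=0$, so every arc of a system is a pair. We use the notation from the proof of Theorem \ref{thm:A}.

Let $\eta$ be cuspidal. The two twists read along $\eta$ are simultaneously conjugate to $(a,b)$. Hence $\eta$ is a labelled system on a disc neighbourhood of itself, and this extends to a labelled system on $D$. By Lemma \ref{lem:basic}(c), all circles can be removed by reductions whose tethers do not end on $\eta$. So $\eta$ is a pair of some vertex of $\mathcal G(x_n)$.

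By Step 1 of that proof, an element of $\Stab(x_n)$ sends $\eta$ to some $\alpha_i$. The elements \eqref{eq:theta} permute the $\alpha_i$ transitively, which proves the first claim.

Now let $\eta$ be matching, with twist $t$ at both ends. In a disc neighbourhood of $\eta$, draw two segments from the ends of $\eta$ to the boundary, otherwise disjoint from $\eta$. Their complement in this neighbourhood is simply connected. Labelling one of its lifts by a vertex on the axis of $t$ gives a labelling there. Extend it to a labelled system $\Sigma$, which meets $\eta$ only in its ends.

We may assume that these ends lie on different pairs. Suppose instead that they lie on the same pair $\alpha$. Then the disc bounded by $\alpha\cup\eta$ contains another pair that is not surrounded by a circle within this disc. For otherwise, by Lemma \ref{lem:basic}(a), the monodromy along a curve just inside $\alpha\cup\eta$ would be trivial. The two twists read along $\alpha$ would then be equal, contradicting Lemma \ref{lem:basic}(b). Join $\alpha$ to this other pair by a band inside the disc, and rewind. The resulting flip separates the ends of $\eta$.

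The union of $\eta$ with the two pairs at its ends is now an arc. By Lemma \ref{lem:basic}(c), every innermost circle that is not empty has an admissible tether disjoint from this arc. So we can remove all circles without touching it. After applying an element of $\Stab(x_n)$, we have $\Sigma=\Sigma_0$ and $\eta=\varphi([p_2,p_3])$ with $\varphi\in R_m$.

The tuple $y=x_n\cdot\varphi$ is paired and satisfies $y_2=y_3$, so $(y_1,y_2)$ determines $(y_3,y_4)$. Using the full twist on the first four strands and the half twists along $\alpha_3,\ldots,\alpha_m$, all of which preserve $[p_2,p_3]$, we can arrange that
\[
y=(a,\,b,\,b,\,b^{-1}ab,\,a,\,b,\ldots,a,\,b).
\]
If $\varphi$ and $\varphi'$ are obtained in this way from two matching paths, then $\varphi'\varphi^{-1}$ fixes $x_n$ and sends the first path to the second.
\end{proof}

We finish the section by proving Theorem \ref{thm:D}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
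Over a double zero of $q^2-p^3$, the Weierstrass model has a fibre of Kodaira type $I_2$ or $II$, whose monodromy has trace $2$ or $1$ respectively \cite{Mir89}. The product of the positive Dehn twists along two curves with intersection number $k$ has trace $2-k^2$. Hence a contracted path is matching or cuspidal.

Conversely, let $\eta$ be a matching or cuspidal path for $f_{u_0}$. After an isotopy it lies in $D$. By Proposition \ref{prop:paths}, it is the image of one of the two paths in Lemma \ref{lem:real} under an element of $\Stab(x_n)$. By the proof of Theorem \ref{thm:C}, this element is realised by a loop in $U_d$. Following this loop in the appropriate direction, and then the degeneration of Lemma \ref{lem:real}, contracts $\eta$.
\end{proof}

\section{Livn\'e's reduction in one-parameter families}\label{sec:livne}

This section proves Theorem \ref{thm:connected}. It uses only the definitions of Section 2 and Lemma \ref{lem:basic}. We first connect any two labelled systems while allowing circles, and then eliminate the circles from the whole sequence.

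\subsection{Moves between labelled systems}

By a \emph{move} we mean the deletion of an empty circle, an absorption, a flip, or the inverse of one of these.

\begin{lemma}\label{lem:self}
A surgery along an admissible band $\gamma$ with both ends on the same component $\alpha$ is either the inverse of an absorption or a composition of three flips.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ meets $\alpha$ twice on the same side, as it must if $\alpha$ is a circle. Then the surgery splits $\alpha$ into two components, at least one of which is a circle. The dual band joins them, so the surgery is the inverse of an absorption.

Otherwise $\alpha$ is an arc and $\gamma$ meets it on opposite sides. In this case the surgery turns $\alpha$ into a single arc. Let $I\subset\alpha$ be the interval between the ends of $\gamma$, and let $\kappa=\gamma\cup I$. The two components of $\alpha\setminus I$ lie on different sides of the simple closed curve $\kappa$. So exactly one of them lies inside $\kappa$, and it ends at a branch point. All other components of $\Sigma$ inside $\kappa$ are pairs or circles.

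We claim that some pair $\alpha'$ inside $\kappa$ is not surrounded by a circle inside $\kappa$. If there were none, then by Lemma \ref{lem:basic}(a) the monodromy along $\kappa$ would be a twist or its inverse. However, the deck transformation given by $\kappa$ carries the wall at one end of a lift of $\gamma$ to the wall at the other end. These walls have the same label, so the monodromy preserves an edge of $T$ and has finite order. This proves the claim.

Choose a band $\gamma'$ inside $\kappa$ from the interior of $I$ to $\alpha'$, and make it admissible by rewinding. It joins two different arcs in $\Sigma$, and also in $\Sigma_\gamma$. In $\Sigma_{\gamma'}$ the ends of $\gamma$ lie on different arcs, because $\alpha$ has been cut between them. Hence each step of
\[
\Sigma\longrightarrow\Sigma_{\gamma'}\longrightarrow(\Sigma_{\gamma'})_\gamma=(\Sigma_\gamma)_{\gamma'}\longrightarrow\Sigma_\gamma
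\]
is a flip.
\end{proof}

\begin{proposition}\label{prop:moves}
Any two labelled systems for $x$ are related by a finite sequence of moves.
\end{proposition}

\begin{proof}
Near a branch point, the labels of a system run along the axis of the local monodromy $t$. The vertices of this axis form a single $\langle t\rangle$-orbit. A full rotation of a small disc about the branch point is an allowed isotopy, and it shifts these labels by $t^{\pm1}$. We may therefore assume that the two systems agree, with their labels, near $\B\cup\partial D$.

Represent them by equivariant maps $F_0,F_1:P\to T$ that agree over a neighbourhood of $\B\cup\partial D$. The geodesic homotopy $F:P\times[0,1]\to T$ is equivariant and is stationary over this neighbourhood.

Consider the open set where $F$ takes values in the middle third of an edge. There $F$ descends to a section of a real line bundle, since a coordinate centred at the midpoint is well defined up to sign. By relative smoothing and transversality we can make this section transverse to zero. The preimage of the midpoints then descends to a surface $W\subset D\times[0,1]$. It interpolates between the two systems and is a product near $(\B\cup\partial D)\times[0,1]$.

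After a small ambient isotopy, the projection $W\to[0,1]$ is a Morse function with distinct critical values. Each regular level is a labelled system, and it changes only by isotopy between critical values. At a minimum or a maximum, an empty circle is created or deleted. At a saddle, the system undergoes surgery along a short band. The two ends of a lift of this band map to the same midpoint, so the band is admissible. By Lemma \ref{lem:self}, every such change is a composition of moves.
\end{proof}

\subsection{Tethers}

Let $c$ be an innermost circle that is not empty. Consider its tethers up to isotopy, with the ends free to slide along $\Sigma$. Two tethers are \emph{adjacent} if they end on different pairs and have disjoint representatives. Uncoloured versions of this graph appear in \cite{HV17}, and the first half of the next proof uses Putman's method \cite{Put08}.

\begin{lemma}\label{lem:tether}
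Any two admissible tethers of $c$ are joined by a sequence of admissible tethers in which consecutive terms are adjacent.
\end{lemma}

\begin{proof}
We first ignore admissibility. Identify the disc bounded by $c$ with a standard disc containing the pairs $\alpha_1,\ldots,\alpha_j$, where $j\ge3$ by Lemma \ref{lem:basic}(c). Let $\tau_i$ be the vertical tether from below to $\alpha_i$. The group $R_j$ preserves adjacency and is transitive on tethers.

All the generators $\sigma_{2i-1}$ and $\theta_i$ with $i\ge2$ fix $\tau_1$. The remaining generators $\sigma_1$ and $\theta_1$ are supported away from $\tau_3\cup\alpha_3$, so $\tau_3$ is adjacent both to $\tau_1$ and to its image under either of them. Thus every generator preserves the component of $\tau_1$ in the adjacency graph. By transitivity, the graph is connected.

Now join the two given tethers by a sequence of adjacent ones, and rewind each intermediate term. Rewinding a tether is a Dehn twist supported near its own pair, which the two neighbouring tethers avoid. So adjacency is preserved.
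\end{proof}

\subsection{Elimination of circles}

Fix $k\ge1$. For labelled systems with fewer than $k$ circles, write $\Sigma\approx\Sigma'$ if they are related by moves through systems with fewer than $k$ circles.

\begin{lemma}\label{lem:confluent}
If $\Sigma$ has exactly $k$ circles, then any two reductions of $\Sigma$ are equivalent under $\approx$.
\end{lemma}

\begin{proof}
Reductions of two different innermost circles take place in disjoint discs. Performing both gives a system with $k-2$ circles, which is one move away from each of them.

An empty circle has only one reduction. For two reductions of the same non-empty circle $c$, Lemma \ref{lem:tether} allows us to assume that their tethers $\tau$ and $\tau'$ are adjacent. In $\Sigma_\tau$ the circle $c$ has become part of the pair on which $\tau$ ends, so $\tau'$ joins two different arcs. The same holds with $\tau$ and $\tau'$ exchanged. Therefore
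\[
\Sigma_\tau\longrightarrow(\Sigma_\tau)_{\tau'}=(\Sigma_{\tau'})_\tau\longleftarrow\Sigma_{\tau'}
\]
consists of two flips between systems with $k-1$ circles.
\end{proof}

We can thus attach a class $r(\Sigma)$ for the relation $\approx$ to every labelled system with at most $k$ circles. It is the class of $\Sigma$ itself if $\Sigma$ has fewer than $k$ circles, and the class of any reduction otherwise. In either case, a reduction of $\Sigma$ has the same value of $r$ as $\Sigma$.

\begin{lemma}\label{lem:invariant}
If $\Sigma$ and $\Sigma'$ have at most $k$ circles and differ by one move, then $r(\Sigma)=r(\Sigma')$.
\end{lemma}

\begin{proof}
This is clear if both have fewer than $k$ circles. By symmetry we may assume that $\Sigma$ has exactly $k$. The move from $\Sigma$ to $\Sigma'$ is then a deletion, an absorption or a flip. A deletion is a reduction, so suppose that $\Sigma'=\Sigma_\gamma$, where $\gamma$ joins two different components. Choose an innermost circle $c$ of $\Sigma$.

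\smallskip
\textbf{Case 1.} The circle $c$ is empty. Let $\Sigma^-$ be obtained by deleting it.

If $\gamma$ has an end on $c$, then the surgery merely adds a finger to the other component. Hence $\Sigma'$ is isotopic to $\Sigma^-$ as a labelled system, and we are done.

Otherwise $c$ is still empty in $\Sigma'$, and deleting it gives $(\Sigma^-)_\gamma$. Since $\Sigma^-\approx(\Sigma^-)_\gamma$, we obtain $r(\Sigma)=r(\Sigma')$.

\smallskip
\textbf{Case 2.} The circle $c$ is not empty.

If $\gamma$ is a tether of $c$, then the move is a reduction. If not, we can find an admissible tether $\tau$ of $c$ that is disjoint from $\gamma$ and ends on a pair not met by $\gamma$. This is clear when $\gamma$ lies outside $c$, even if it has an end on $c$. When $\gamma$ lies inside $c$, it joins two pairs, and its union with them does not separate the disc bounded by $c$. By Lemma \ref{lem:basic}(c) there is a third pair, and we take a tether to it and rewind.

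Put $\Sigma''=(\Sigma_\tau)_\gamma=(\Sigma_\gamma)_\tau$. In $\Sigma_\tau$, the band $\gamma$ still joins two different components. So $\Sigma_\tau\approx\Sigma''$, and $r(\Sigma)$ is the class of $\Sigma''$.

It remains to compare $\Sigma''$ with $\Sigma'=\Sigma_\gamma$, in which $\tau$ joins two different components. If the surgery along $\gamma$ is an absorption, then $\Sigma'$ has $k-1$ circles and $\Sigma'\approx\Sigma''$. If it is a flip, then $c$ is still an innermost circle of $\Sigma'$ and $\tau$ is an admissible tether of it, so $\Sigma''$ is a reduction of $\Sigma'$. In both situations $r(\Sigma')$ is the class of $\Sigma''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connected}]
By Proposition \ref{prop:moves}, any two vertices of $\mathcal G(x)$ are related by a sequence of moves. Choose such a sequence for which the largest number $k$ of circles that occurs is as small as possible.

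Suppose that $k\ge1$. By Lemma \ref{lem:invariant}, the function $r$ is constant along the sequence. The two vertices have no circles, so they are related by moves through systems with fewer than $k$ circles. This contradicts the choice of the sequence.

Hence $k=0$, and every move in the sequence is a flip.
\end{proof}

\end{document}
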